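\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\Ch}{{\rm Ch}}
\newcommand{\sA}{{\sf A}}
\newcommand{\sB}{{\sf B}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\supp}{spt}

\begin{document}

\title[The volume measure of uniformly Finslerian $\CD^*(K,N)$-spaces]
{Rectifiability and bounded density for uniformly Finslerian spaces with Ricci curvature bounded below}
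\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,\sfd,\mm)$ be a $\CD^*(K,N)$-space whose Cheeger energy satisfies the parallelogram law up to a constant factor. We prove that $X$ is non-branching and $n$-rectifiable for a single integer $n$, and that $\mm$ has a \emph{locally bounded} density with respect to $\cH^n$. Moreover $\mm(B_r(x))\le Cr^n$ at \emph{every} point, locally uniformly. The result covers $\RCD^*(K,N)$-spaces, as well as possibly collapsed limits of reversible Finsler manifolds with a lower Ricci bound and bounded uniformity constant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper compares the reference measure of a space with synthetic Ricci curvature bounded below with the Hausdorff measures of its distance. Throughout, $K\in\R$, $N\in(1,\infty)$, and $(X,\sfd,\mm)$ is a complete separable metric measure space with $\supp\mm=X$, not reduced to a point.

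For limits of Riemannian manifolds, rectifiability and absolute continuity of the limit measure are due to J. Cheeger and T. H. Colding \cite{CC}, and constancy of the dimension to T. H. Colding and A. Naber \cite{CN}. For $\RCD^*(K,N)$-spaces, A. Mondino and A. Naber \cite{MN} proved metric rectifiability. M. Kell and A. Mondino \cite{KM} then proved that $\mm\ll\cH^k$ on the $k$-dimensional regular set; see also \cite{DMR,GP}. Finally E. Bru\`e and D. Semola \cite{BrS} showed that only one $k$ matters.

\begin{theorem}[\cite{MN,KM,BrS}]\label{thm:old}
If $(X,\sfd,\mm)$ is an $\RCD^*(K,N)$-space, then $\mm=\theta\,\cH^n\llcorner\cR$ for an integer $n\le N$, an $n$-rectifiable set $\cR$ and a Borel function $\theta$.
\end{theorem}

Two questions arise. The first is whether infinitesimal Hilbertianity is needed. Rectifiability of $\CD$-spaces is a central open problem, and the results available assume that $\mm$ has positive and finite densities. Under such an assumption rectifiability follows from uniqueness of tangents (M. Magnabosco, A. Mondino and T. Rossi \cite{MMR,MR}), or from the density exponent being $N$ (S. Li \cite{Li}). The second question is how large $\theta$ can be. It is constant if $n=N$ \cite{BGHZ}, and T. Ren \cite{Ren} recently proved that $\log\theta\in L^2_{\rm loc}(\mm)$ on every $\RCD^*(K,N)$-space.

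We make progress on both. Given $\Lambda\ge1$, call $(X,\sfd,\mm)$ \emph{$\Lambda$-Hilbertian} if its Cheeger energy satisfies
\begin{equation}\label{eq:Lambda}
\tfrac2\Lambda\Ch(g)\le\Ch(f+g)+\Ch(f-g)-2\Ch(f)\le2\Lambda\Ch(g)
\qquad\forall f,g\in W^{1,2}(X).
\end{equation}
The case $\Lambda=1$ is infinitesimal Hilbertianity. Every compact reversible Finsler manifold is $\Lambda$-Hilbertian for some $\Lambda$.

\begin{theorem}\label{thm:main}
Let $(X,\sfd,\mm)$ be a $\Lambda$-Hilbertian $\CD^*(K,N)$-space. There is an integer $n\in[1,N]$ with the following properties.
\begin{enumerate}
\item[(i)] $\mm=\theta\,\cH^n\llcorner\cR$, where $\cR$ is a countable union of Borel sets bi-Lipschitz to subsets of $\R^n$.
\item[(ii)] $\theta$ is locally bounded. More precisely, if $B$ is a ball of radius $r\le R$ and $\mm(B\cap\{\theta\le\Theta\})\ge\mm(B)/2$, then
\[
\|\theta\|_{L^\infty(B,\mm)}\le C\,\frac{\Theta^2r^n}{\mm(B)},\qquad C=C(K,N,\Lambda,R).
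\]
\item[(iii)] For every $x\in X$ and $r\le R$ we have $\mm(B_r(x))\le C\|\theta\|_{L^\infty(B_r(x),\mm)}\,r^n$.
\end{enumerate}
\end{theorem}

Part (i) extends Theorem \ref{thm:old} beyond the Hilbertian setting, with no assumption on tangents or densities. Parts (ii) and (iii) improve $\mm\ll\cH^n$ to a local inequality $\mm\le C\cH^n$. To our knowledge they are new also for $\RCD^*(K,N)$-spaces and for collapsed Ricci limits.

The main tool is a Lipschitz estimate for almost minimizing curves. The \emph{excess} of an absolutely continuous curve $\sigma:[0,1]\to X$ is
\[
\exc(\sigma):=\tfrac12\int_0^1|\dot\sigma_t|^2\,dt-\tfrac12\sfd^2(\sigma_0,\sigma_1).
\]

\begin{theorem}\label{thm:curves}
Let $(X,\sfd,\mm)$ be a $\Lambda$-Hilbertian $\CD^*(K,N)$-space. Let $\sigma,\sigma'$ be curves in $B_R(p)$ starting at $p$, both with excess at most $r^2$. If $0<\delta\le s\le t\le1-\delta$, then
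\[
\sfd(\sigma_s,\sigma'_s)\le r\quad\Longrightarrow\quad\sfd(\sigma_t,\sigma'_t)\le C(K,N,\Lambda,R,\delta)\,r .
\]
In particular $X$ is non-branching.
\end{theorem}

Since \eqref{eq:Lambda} passes to limits, we obtain a Finsler version of the structure theory of \cite{CC,CN}.

\begin{corollary}\label{cor:Finsler}
Consider a sequence of complete reversible Finsler manifolds with smooth measures. Assume that ${\rm Ric}_N\ge K$ and that the fundamental tensors satisfy $\Lambda^{-1}F^2(w)\le g_v(w,w)\le\Lambda F^2(w)$. Then the conclusions of Theorems \ref{thm:main} and \ref{thm:curves} hold in any pointed measured Gromov--Hausdorff limit that is not a point.
\end{corollary}

The half-line with measure $x^{N-1}dx$ shows that $\theta$ has no positive lower bound, and the exponent in (iii) is attained at almost every point. Hypothesis \eqref{eq:Lambda} cannot simply be dropped: Magnabosco \cite{Ma} constructed branching $\CD(0,N)$-spaces of non-constant dimension. We do \emph{not} decide whether every $\CD^*(K,N)$-space is rectifiable when the dimension is allowed to vary.

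\medskip
Let us describe the proof. We use neither the heat flow, nor Bochner's inequality, nor the splitting theorem. Condition \eqref{eq:Lambda} makes sums of Kantorovich potentials supersolutions of uniformly elliptic equations. Together with the curvature-dimension inequality, this shows that a geodesic has few almost-prolongations, and a partial transport problem shows that they stay together (Section \ref{S:curves}). Contractions along geodesics are therefore bi-Lipschitz. Composing them, we show that Cheeger's charts are bi-Lipschitz on large sets (Section \ref{S:flows}). The bound on $\theta$ comes from a non-smooth substitute for the conservation of the Wronskian of Jacobi fields (Section \ref{S:main}).

Several ingredients have precedents. Lemmas \ref{lem:first} and \ref{lem:CD} are variants of N. Gigli's proof of the Laplacian comparison \cite{Gi}. Integral excess estimates, and the comparison of balls along a geodesic, go back to \cite{CN}. Q. Deng \cite{De} extended them to $\RCD$-spaces and deduced non-branching there, using Hessian bounds. Lemma \ref{lem:A} is inspired by N. Juillet's disproof of the Brunn--Minkowski inequality in the Heisenberg group \cite{Ju}. We treat partial transport as in \cite{CMc}. As in \cite{KM}, the absolute continuity of $\mm$ ultimately rests on the work of G. De Philippis and F. Rindler, here through \cite{DMR}.

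\section{Preliminaries}

From now on $(X,\sfd,\mm)$ is a $\Lambda$-Hilbertian $\CD^*(K,N)$-space. Decreasing $K$ and increasing $N$, we assume $K\le0$ and $N\ge2$. The bound $n\le N$ will only use \eqref{eq:contr}, which holds for the original $N$. Geodesics are minimizing, have constant speed and, unless otherwise stated, are defined on $[0,1]$. Integrals are taken with respect to $\mm$ when no measure is indicated.

\subsection{Lipschitz differentiability spaces}
The space $X$ is proper and geodesic. On balls of radius at most $R$ it is doubling and supports a $(1,1)$-Poincar\'e inequality, with constants depending on $K,N,R$ \cite{BS,Ra}. Hence the Sobolev and John--Nirenberg inequalities hold \cite{BB}.

By Cheeger's theorem \cite{Ch}, almost all of $X$ is covered by countably many disjoint \emph{charts} $(U,\phi)$. Here $U$ is Borel, $\phi:X\to\R^{n}$ is Lipschitz, and $n\geq1$ depends on the chart. For every locally Lipschitz $u$ and a.e. $x\in U$ there is a unique $du(x)\in\R^n$ with
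\[
u(y)-u(x)=du(x)\cdot(\phi(y)-\phi(x))+o(\sfd(x,y)).
\]
We write $T_x^*$ for $\R^n$ with the norm $|\xi|=\Lip(\xi\cdot\phi)(x)$, and $T_x$ for its dual. Subdividing the charts, we assume that on each of them these norms are uniformly comparable to the euclidean one. We use the following known facts.
\begin{itemize}
\item $|du|=\Lip u$ is the minimal weak upper gradient of $u$ \cite{Ch}. As the ascending slope is an upper gradient, it also equals $|du|$ a.e.
\item If equi-Lipschitz functions converge locally uniformly, their differentials converge weakly in $L^2_{\rm loc}$ \cite{Ch}.
\item If $x$ is a density point of $A$, then $\sfd(y,A)=o(\sfd(x,y))$ as $y\to x$. In particular $du(x)$ is determined by $u|_A$.
\item $\phi_\sharp(\mm\llcorner U)$ is absolutely continuous with respect to Lebesgue measure \cite{DMR}.
\end{itemize}

\begin{lemma}\label{lem:J}
For a.e. $x$ the function $H=\frac12|\cdot|^2$ is $C^1$ on $T^*_x$, and its differential $J:T_x^*\to T_x$ satisfies
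\begin{equation}\label{eq:J}
(\xi-\xi')(J\xi-J\xi')\ge\Lambda^{-1}|\xi-\xi'|^2,\qquad|J\xi-J\xi'|\le\Lambda|\xi-\xi'|.
\end{equation}
\end{lemma}

\begin{proof}
Let $f,g,\chi$ be Lipschitz, $\chi$ with compact support. Let $s_k:\R\to\R$ be sawtooth functions with $|s_k'|=1$ and $|s_k|\le1/k$. Apply \eqref{eq:Lambda} to $\chi s_k(f)$ and $\chi s_k(g)$. Their differentials are $\pm\chi df+O(1/k)$ and $\pm\chi dg+O(1/k)$, and the signs do not affect the integrands. Letting $k\to\infty$, and using that $\chi$ is arbitrary, we obtain the pointwise form of \eqref{eq:Lambda}. Taking for $f,g$ rational combinations of chart components, we get for a.e. $x$ and all $\xi,\xi'$
\[
\Lambda^{-1}|\xi'|^2\le H(\xi+\xi')+H(\xi-\xi')-2H(\xi)\le\Lambda|\xi'|^2.
\]
The Hessians of the mollifications of $H$ satisfy the same bounds. Then \eqref{eq:J} follows by integration and the Cauchy--Schwarz inequality.
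\end{proof}

We set $\nabla u:=J(du)$. The map $J$ is odd and $1$-homogeneous, but not linear. Fix a countable dense set $\mathcal P\subset X$ and write $\sfd_p:=\sfd(p,\cdot)$.

\begin{lemma}\label{lem:span}
For a.e. $x$ the vectors $\nabla\sfd_p(x)$, $p\in\mathcal P$, span $T_x$.
\end{lemma}

\begin{proof}
Fix a chart $(U,\phi)$, a rational $\xi\ne0$ and $\varepsilon>0$. By the theorems of Egorov and Lusin, almost all of $U$ is covered by countably many compact sets $A$ on which $\xi\cdot\phi$ is $L_A$-Lipschitz, with $L_A\le|\xi|+\varepsilon$ at all points of $A$. An $L_A$-Lipschitz extension $u$ of $\xi\cdot\phi|_A$ equals $\inf_{p\in\mathcal P}(u(p)+L_A\sfd_p)$. Approximating by finite minima and using Mazur's lemma, we find that $\xi/L_A$ lies in the closed convex hull of the unit covectors $d\sfd_p(x)$, for a.e. $x\in A$.

Hence for a.e. $x$ this hull is the unit ball of $T_x^*$. The ball is strictly convex, so every unit $\xi$ is a limit of covectors $d\sfd_p(x)$. Along such a sequence $\xi(\nabla\sfd_p)\to1$. Thus no unit covector annihilates all the $\nabla\sfd_p(x)$.
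\end{proof}

\subsection{$\CD^*(K,N)$-spaces}
For a finite measure $\mu$ whose absolutely continuous part has density $\rho$, put $\cU(\mu):=\int\rho^{1-1/N}$. Let $\mu_0,\mu_1$ have equal mass and compact supports, with $\sfd\le D$ on $\supp\mu_0\times\supp\mu_1$. Put $\kappa:=D\sqrt{|K|/N}$. The $\CD^*(K,N)$ condition (see \cite{BS} and \cite[Section 2.2]{KM}) provides an optimal plan on geodesics from $\mu_0$ to $\mu_1$ whose marginals $\mu_t$ satisfy
\begin{equation}\label{eq:CD}
\cU(\mu_t)\ge\frac{\sinh((1-t)\kappa)}{\sinh\kappa}\,\cU(\mu_0)+\frac{\sinh(t\kappa)}{\sinh\kappa}\,\cU(\mu_1),
\end{equation}
with the usual interpretation if $\kappa=0$.

For compact $A\subset\bar B_D(p)$, let $A_t$ be the set of points $\gamma_t$, where $\gamma$ is a geodesic from $p$ to a point of $A$. Taking $\mu_0=\delta_p$ and using H\"older's inequality gives
\begin{equation}\label{eq:contr}
\mm(A_t)\ge\Big(\frac{\sinh t\kappa}{\sinh\kappa}\Big)^N\mm(A)\ge\max\{ct^N,\,1-C(1-t)\}\,\mm(A),
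\end{equation}
where $c,C>0$ depend on $K,N,D$. We record two consequences.

First, contracting closed balls about $p$ by factors $t\uparrow1$, we see that \emph{for every $p$, almost every point is an interior point of a geodesic starting at $p$.}

Second, for compact $\Omega\subset\bar B_D(p)$ and $t\ge1/2$ there is a Markov kernel $P$ such that
\begin{equation}\label{eq:kernel}
P(y,\cdot)\text{ is concentrated on }\{y\}_t,\qquad P(\mm\llcorner\Omega)\le(1+C(1-t))\,\mm .
\end{equation}
Indeed, \eqref{eq:contr} is the hypothesis of the marriage theorem for measures \cite[Theorem 11]{St}. That theorem says the following. Given a closed relation $\mathsf R$ between compact spaces and finite measures with $\mu(A)\le\nu(\mathsf R(A))$ for all compact $A$, there is a measure on $\mathsf R$ with first marginal $\mu$ and second marginal at most $\nu$. (One reduces to equal masses by adding a point related to everything.)

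\subsection{Potentials}
Let $c_\tau:=\sfd^2/(2\tau)$. A \emph{$\tau$-potential} is a function
\[
\psi(y)=\min_{x\in Z}\{a(x)+c_\tau(x,y)\},
\]
where $Z\neq\emptyset$ is closed and $a:Z\to\R$ is lower semicontinuous and bounded below. It is locally Lipschitz. A minimizer $x$ is called a \emph{target} of $y$. We say that $\psi$ \emph{calibrates} $(\mu,\nu)$ if some coupling of $\mu$ and $\nu$ sends almost every point to one of its targets. In that case every optimal coupling does so.

\begin{lemma}\label{lem:first}
Let $\psi$ be a $\tau$-potential and $u$ be locally Lipschitz. For a.e. $y$, every geodesic $\gamma$ from $y$ to a target of $y$ satisfies $\frac{d}{dt}\big|_{0^+}u(\gamma_t)=-\tau\,du(\nabla\psi)(y)$.
\end{lemma}

\begin{proof}
By homogeneity take $\tau=1$. Let $\ell$ be the length of $\gamma$. The ascending slope of $\psi$ at $y$ is at most $\ell$, and $\psi(\gamma_t)\le\psi(y)-t\ell^2+t^2\ell^2/2$. So $|d\psi|(y)=\ell$ for a.e. $y$. If $u$ and $\psi$ are differentiable at $y$, then for every $\varepsilon\in\R$
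\[
\liminf_{t\downarrow0}\varepsilon\,\frac{u(\gamma_t)-u(y)}t\ge\ell^2-\ell\,|d\psi+\varepsilon du|\ge H(d\psi)-H(d\psi+\varepsilon du).
\]
Divide by $|\varepsilon|$ and let $\varepsilon\to0$ from either side.
\end{proof}

\begin{lemma}\label{lem:CD}
Let $\zeta\ge0$ be Lipschitz with compact support, and put $\mu=\zeta^{2N}\mm$, $\eta=\zeta^{2N-2}$. If a $\tau$-potential $\psi$ calibrates $(\mu,\nu)$, and $\kappa$ is as in \eqref{eq:CD}, then
\begin{equation}\label{eq:key}
\frac{\kappa}{\sinh\kappa}\,\cU(\nu)\le\kappa\coth\kappa\int\eta+\frac\tau N\int d\eta(\nabla\psi).
\end{equation}
\end{lemma}

\begin{proof}
Take $\mu_t$ as in \eqref{eq:CD}, all supported in a ball $\Omega$, and set $\zeta_t=\zeta+t$. Bounding the concave function $\rho\mapsto\rho^{1-1/N}$ by its tangent at $\zeta_t^{2N}$, we get
\[
\cU(\mu_t)\le\big(1-\tfrac1N\big)\int\zeta_t^{-2}\,d(\mu_t-\mu)+\int_\Omega\Big[\big(1-\tfrac1N\big)\zeta_t^{-2}\zeta^{2N}+\tfrac1N\zeta_t^{2N-2}\Big].
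\]
The bracket equals $\eta$ at $t=0$. Its $t$-derivative is bounded and tends to $0$ pointwise as $t\downarrow0$. So the last integral is $\int\eta+o(t)$.

Along the geodesics of the plan, $t^{-1}|\zeta_t^{-2}(\gamma_t)-\zeta_t^{-2}(\gamma_0)|\le C\zeta^{-3}(\gamma_0)$, and $\zeta^{-3}$ is $\mu$-integrable. By Lemma \ref{lem:first} and dominated convergence, the first term is $t\frac\tau N\int d\eta(\nabla\psi)+o(t)$. Compare with \eqref{eq:CD}, noting that $\cU(\mu)=\int\eta$.
\end{proof}

We write $\Delta\psi\le F$ on an open set if $\int d\eta(\nabla\psi)\ge-F\int\eta$ for all Lipschitz $\eta\ge0$ with compact support in it. In \eqref{eq:key} we may take for $\nu$ the image of $\mu$ under a Borel selection of targets. Since $\cU(\nu)\geq0$, and a general $\eta$ is approximated by powers $\zeta^{2N-2}$, we obtain
\begin{equation}\label{eq:Lap}
\Delta\psi\le C(K,N,D)/\tau\quad\text{on }\Omega
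\end{equation}
whenever $\psi$ is a $\tau$-potential and $\Omega$ and its targets lie in a set of diameter $D$.

\begin{lemma}\label{lem:Harnack}
Let $r\le R$ and $F>0$. Let $\psi_1,\psi_2$ be locally Lipschitz, with $\Delta\psi_i\le F$ and $u:=\psi_1+\psi_2\ge0$ on $B_{100r}(x)$. Put $m_0:=\inf_{B_r(x)}u+Fr^2$. There are $\varkappa>1$ and $C$, depending on $K,N,\Lambda,R$, such that
\begin{equation}\label{eq:Harnack}
\Big(\fint_{B_r(x)}u^\varkappa\Big)^{1/\varkappa}+r\fint_{B_r(x)}|du|\le Cm_0 .
\end{equation}
Moreover, if $0\le\eta\le1$ is $(L/r)$-Lipschitz and supported in $B_r(x)$, then
\begin{equation}\label{eq:lowerLap}
\int d\eta(\nabla\psi_1)\le C(1+L)\,m_0\,r^{-2}\,\mm(B_r(x)).
\end{equation}
\end{lemma}

\begin{proof}
Let $W=\nabla\psi_1+\nabla\psi_2=J(d\psi_1)-J(-d\psi_2)$. By \eqref{eq:J}, $du(W)\ge\Lambda^{-1}|du|^2$ and $|W|\le\Lambda|du|$. With $\bar u=u+Fr^2$ we have $\int d\eta(W)\ge-2r^{-2}\int\eta\bar u$ for $\eta\ge0$. Testing with $\eta=\chi^2\bar u^{-\alpha}$, where $\alpha>0$ and $\chi$ is a cut-off function, gives
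\begin{equation}\label{eq:Cacc}
\int\chi^2\bar u^{-1-\alpha}|du|^2\le C(1+\alpha^{-2})\int\big(|d\chi|^2+r^{-2}\chi^2\big)\bar u^{1-\alpha}.
\end{equation}
Moser's proof of the weak Harnack inequality (\cite[Theorem 8.18]{GT}, \cite[Chapter 8]{BB}) uses only \eqref{eq:Cacc} and the doubling, Sobolev and John--Nirenberg inequalities. The range $\alpha>1$ bounds $\inf\bar u$ from below by negative moments. The case $\alpha=1$ links small negative and positive moments. The range $\alpha<1$ raises the positive exponent to some $\varkappa\in(1,2)$. Thus $(\fint_{B_{2r}(x)}\bar u^\varkappa)^{1/\varkappa}\le Cm_0$.

Taking $\alpha=\varkappa-1$ in \eqref{eq:Cacc} and using
$\int|du|\le(\int\bar u^{-\varkappa}|du|^2)^{1/2}(\int\bar u^\varkappa)^{1/2}$
completes the proof of \eqref{eq:Harnack}. Finally,
$\int d\eta(\nabla\psi_1)\le\int d\eta(W)+F\int\eta$, which gives \eqref{eq:lowerLap}.
\end{proof}

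\section{Curves with small excess}\label{S:curves}

In this section we prove Theorem \ref{thm:curves}. Constants $c,C$ depend only on $K,N,\Lambda,R,\delta$; further dependence is shown by subscripts. Fix $p\in X$ and $\delta\le s<t\le1-\delta$, and set
\[
\tau:=t-s,\qquad f_s:=c_s(p,\cdot),\qquad E(x,y):=f_s(x)+c_\tau(x,y)-f_t(y).
\]
The triangle inequality gives
\begin{equation}\label{eq:E}
E(x,y)\ge\frac{s\tau}{2t}\Big(\frac{\sfd(p,x)}s-\frac{\sfd(x,y)}\tau\Big)^2\ge0 .
\end{equation}
Moreover $E(\gamma_{s/t},y)=0$ for every geodesic $\gamma$ from $p$ to $y$.

\begin{lemma}\label{lem:A}
Let $x_0\in B_R(p)$, $r\le1$, $L\ge1$, and
\[
S:=\Big\{y:\ \min_{x\in\bar B_r(x_0)}E(x,y)\le Lr^2/\tau\Big\}.
\]
Then $S\subset B_{C_L(\tau+r)}(x_0)$ and $\mm(S)\le C_L\,\mm(B_r(x_0))$.
\end{lemma}

\begin{proof}
The inclusion follows from \eqref{eq:E}, so $S$ is compact. Assume $\mm(S)>0$. Let $0\le\zeta\le1$ be $(1/r)$-Lipschitz, equal to $1$ on $B_r(x_0)$ and zero outside $B_{2r}(x_0)$. Let $\nu$ be the multiple of $\mm\llcorner S$ with the same mass as $\mu=\zeta^{2N}\mm$. By Kantorovich duality, $(\mu,\nu)$ is calibrated by some $\psi=\min_{y\in S}\{a(y)+c_\tau(y,\cdot)\}$ with $a$ continuous. Normalize $a$ so that $\min_S(a+f_t)=0$. Then
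\[
u:=\psi+f_s=\min_{y\in S}\{E(\cdot,y)+a(y)+f_t(y)\}
\]
satisfies $u\ge0$ and $\min_{\bar B_r(x_0)}u\le Lr^2/\tau$. By \eqref{eq:Lap}, and by \eqref{eq:lowerLap} on $B_{3r}(x_0)$, the right side of \eqref{eq:key} is at most $C_L\mm(B_r(x_0))$. On the other hand $\cU(\nu)\ge\mm(S)^{1/N}\mm(B_r(x_0))^{1-1/N}$.
\end{proof}

For a curve $\sigma$ starting at $p$, put
\[
g_t:=c_{1-t}(\cdot,\sigma_1)-c_1(p,\sigma_1).
\]
Then $f_t+g_t\ge0$ on $X$, and $(f_t+g_t)(\sigma_t)\le\exc(\sigma)$.

\begin{lemma}\label{lem:B}
Let $\sigma$ be a curve in $B_R(p)$ starting at $p$, with $\exc(\sigma)\le r^2\le1$. Then
\[
\fint_{B_r(\sigma_s)}\fint_{B_r(\sigma_t)}E\le\frac{Cr^2}\tau,\qquad
c\le\frac{\mm(B_r(\sigma_t))}{\mm(B_r(\sigma_s))}\le C .
\]
\end{lemma}

\begin{proof}
The function $\hat E(x,y)=f_s(x)+c_\tau(x,y)+g_t(y)$ satisfies $\hat E\ge E\ge0$ and $\hat E(\sigma_s,\sigma_t)\le r^2$. Lemma \ref{lem:Harnack} applies to it in each variable, with $F=C/\tau$. Apply it to $\hat E(\sigma_s,\cdot)$, and then to $\hat E(\cdot,y)$ for each $y\in B_r(\sigma_t)$. This gives the first claim.

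By Markov's inequality, half of $B_r(\sigma_t)$ then lies in the set $S$ of Lemma \ref{lem:A}, with $x_0=\sigma_s$ and $L=C$. This gives the upper bound on the ratio. The lower bound follows by reversing $\sigma$.
\end{proof}

\begin{proposition}\label{prop:step}
There are $M\geq2$ and $\tau_0,r_0>0$, depending on $K,N,\Lambda,R,\delta$, with the following property. Let $\sigma,\sigma'$ be as in Theorem \ref{thm:curves}, with $\sfd(\sigma_s,\sigma'_s)\le r\le r_0$ and $\tau\le\tau_0$. Then $\sfd(\sigma_t,\sigma'_t)\le2Mr$.
\end{proposition}

\begin{proof}
We shall choose the integer $M$ first, and then $\tau_0,r_0$ small in terms of $M$; in particular $3Mr\le1$. Suppose that $B=\bar B_{Mr}(\sigma_t)$ and $B'=\bar B_{Mr}(\sigma'_t)$ are disjoint. The idea is that one of these balls, contracted towards $p$, leaves room near $\sigma_s$. Filling that room increases $\cU$ by more than \eqref{eq:key} allows.

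Put $x_0=\sigma_s$ and $\omega=\mm(B_r(x_0))$. By Lemma \ref{lem:B} with radius $3r$ and by doubling, for both $y_0=\sigma_t$ and $y_0=\sigma'_t$ we have
\begin{equation}\label{eq:avE}
c\omega\le\mm(B_r(y_0))\le C\omega,\qquad\int_{B_r(x_0)}\int_{B_r(y_0)}E\le C\omega^2r^2/\tau .
\end{equation}

\emph{Step 1: a vacant set.}
By \eqref{eq:kernel} there is a kernel $P$ on $B\cup B'$ with $P(y,\cdot)$ concentrated on $\{E(\cdot,y)=0\}$, such that the densities $w,w'$ of $P(\mm\llcorner B)$ and $P(\mm\llcorner B')$ satisfy
\[
w+w'\le1+C\tau\le3/2 .
\]
One of $w,w'$ is at most $3/4$ on half of $B_r(x_0)$. The rest of the argument is the same in both cases, so assume that it is $w$, and let $y_0=\sigma_t$. Choose a compact $V\subset B_r(x_0)$ with $\mm(V)\ge\omega/3$ and $w\le3/4$ on $V$.

By \eqref{eq:avE} we can fix $L\le C$ such that, with $\lambda:=Lr^2/\tau$, the following holds. If $E\ge\lambda$ a.e. on a product $V_0\times Y_0\subset V\times B_r(y_0)$, then
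\begin{equation}\label{eq:alt}
\mm(V_0)\le\mm(V)/2\quad\text{or}\quad\mm(Y_0)\le\mm(B_r(y_0))/2 .
\end{equation}
Let $S$ be the set of Lemma \ref{lem:A}. It contains $y_0$, and $\mm(S)\le C\omega$. So for some $j\in\{1,\dots,M-1\}$ the annulus $A=B_{(j+1)r}(y_0)\setminus B_{jr}(y_0)$ satisfies
\begin{equation}\label{eq:annulus}
\mm(S\cap A)\le C\omega/M .
\end{equation}
Let $0\le\zeta\le1$ be $(1/r)$-Lipschitz, equal to $1$ on $B_{jr}(y_0)$ and zero outside $B_{(j+1)r}(y_0)$. Set $\mu=\zeta^{2N}\mm$ and $\eta=\zeta^{2N-2}$.

\emph{Step 2: a partial transport.}
Let $h_0=2^{-N-2}$. Let $\pi$ minimize $\int(E-\lambda)\,d\pi$ among measures on $V\times B$ whose marginals satisfy $\nu_2\le h_0\,\mm\llcorner V$ and $\mu_2\le\mu$. Write $|\pi|$ for its mass and put $\mu_1=\mu-\mu_2$.

This becomes an ordinary transport problem if we add to both $V$ and $B$ an isolated point $*$. We give cost $0$ to all pairs containing $*$, and put on the two new points masses that balance the totals and force the pair $(*,*)$ to be charged. Normalize the Kantorovich potentials to vanish at $*$. We obtain a continuous $\beta\ge0$ on $V$ such that
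\[
v(y):=\max\Big\{0,\ \max_{x\in V}\big(\lambda-\beta(x)-E(x,y)\big)\Big\},\qquad y\in X,
\]
satisfies $v(y)=\lambda-\beta(x)-E(x,y)$ $\pi$-a.e. and $v=0$ $\mu_1$-a.e. Note that $0\le v\le\lambda$, that $v=0$ outside $S$, and that $\mu_2$ is concentrated on $S$. The function
\[
\psi:=f_t-v=\min_{x\in X}\big\{f_s(x)-(\lambda-\beta(x))^+\mathbf 1_V(x)+c_\tau(x,\cdot)\big\}
\]
is a $\tau$-potential. It calibrates $(\mu,\nu)$ for $\nu:=P\mu_1+\nu_2$: move $\mu_1$ by $P$ and $\mu_2$ by $\pi$. The supports of $\mu$ and $\nu$ lie in a set of diameter $D\le C(\tau+Mr)$.

Let $V_0\subset V$ be the set where the density of $\nu_2$ is less than $h_0$, and $Y_0\subset B_r(y_0)$ the set where that of $\mu_2$ is less than $1$. Then $E\ge\lambda$ a.e. on $V_0\times Y_0$, since otherwise we could improve $\pi$ by adding mass. By \eqref{eq:alt},
\begin{equation}\label{eq:moved}
|\pi|\ge c\omega .
\end{equation}

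\emph{Step 3: lower bound for $\cU(\nu)$.}
Let $\rho_1,\bar\rho,k$ be the densities of $\mu_1,P\mu_1,\nu_2$. The ratio $\bar\rho/w$ is the conditional expectation of $\rho_1$ under the coupling of $\mm\llcorner B$ and $w\mm$ given by $P$. So Jensen's inequality yields
$\int\bar\rho^{1-1/N}w^{1/N}\ge\cU(\mu_1)$.
By H\"older's inequality and $k\le h_0\mathbf 1_V$,
\[
(\bar\rho+k)^{1-1/N}\big(w+\tfrac14\mathbf 1_V\big)^{1/N}\ge\bar\rho^{1-1/N}w^{1/N}+4^{-1/N}k^{1-1/N}\ge\bar\rho^{1-1/N}w^{1/N}+2k .
\]
As $w+\frac14\mathbf 1_V\le1+C\tau$, we get $(1+C\tau)\,\cU(\nu)\ge\cU(\mu_1)+2|\pi|$.

On $B_{jr}(y_0)$ we have $\eta=1$ and $\rho_1^{1-1/N}\ge\rho_1$. On $A\setminus S$ we have $\rho_1^{1-1/N}=\eta$. Hence $\cU(\mu_1)\ge\int\eta-|\pi|-\mm(S\cap A)$. With \eqref{eq:annulus} and \eqref{eq:moved} this gives
\begin{equation}\label{eq:lower}
(1+C\tau)\,\cU(\nu)\ge\int\eta+c\omega-C\omega/M .
\end{equation}

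\emph{Step 4: upper bound for $\cU(\nu)$.}
Let $0\le\chi\le1$ be $(1/r)$-Lipschitz, equal to $1$ on $B$ and zero outside $B_{2Mr}(y_0)$. Since $f_t+g_t\ge0$ and $(f_t+g_t)(y_0)\le r^2$, estimate \eqref{eq:lowerLap} on $B_{3Mr}(y_0)$ gives
\begin{equation}\label{eq:fbound}
\int d\eta(\nabla f_t)\le C_M\omega,\qquad\int d(\chi^2)(\nabla f_t)\le C_M\omega .
\end{equation}
Put $W=\nabla f_t-\nabla\psi$. By \eqref{eq:J}, $dv(W)\ge\Lambda^{-1}|dv|^2$ and $|W|\le\Lambda|dv|$. By \eqref{eq:Lap} and \eqref{eq:fbound},
\begin{align*}
\int d(\chi^2v)(W)&=\lambda\int d(\chi^2)(\nabla f_t)-\int d\big(\chi^2(\lambda-v)\big)(\nabla f_t)-\int d(\chi^2v)(\nabla\psi)\\
&\le C_M\lambda\omega+C\lambda\,\mm(S)/\tau .
\end{align*}
The left side is at least $(2\Lambda)^{-1}\int\chi^2|dv|^2-C\lambda^2\mm(S)/r^2$. So, once $C_M\tau\le1$,
\[
\int_B|dv|^2\le C\omega r^2/\tau^2,
\]
with $C$ independent of $M$. Now $|d\eta||dv|$ vanishes a.e. outside $S\cap A$. Therefore
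\[
\tau\int d\eta(\nabla\psi)\le C_M\tau\omega+\frac{C\tau}r\,\mm(S\cap A)^{1/2}\Big(\int_B|dv|^2\Big)^{1/2}\le C_M\tau\omega+\frac{C\omega}{\sqrt M}.
\]
Insert this in \eqref{eq:key}, and recall that $D\le C(\tau+Mr)$ and $\int\eta\le C_M\omega$. We obtain
\[
\cU(\nu)\le\int\eta+C_M(\tau+r)\omega+C\omega/\sqrt M .
\]
Together with \eqref{eq:lower} this gives $c\le C/\sqrt M+C_M(\tau+r)$. This is false if $M$ is large and then $\tau_0,r_0$ are small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
Let $k=\lceil1/\tau_0\rceil$. If $(2M)^kr\le r_0$, apply Proposition \ref{prop:step} at most $k$ times, replacing $r$ by $2Mr$ at each step. Otherwise the claim follows from $\sfd(\sigma_t,\sigma'_t)\le2R$. For two geodesics that agree on an initial interval, let $r\downarrow0$ and then $\delta\downarrow0$.
\end{proof}

\begin{corollary}\label{cor:bilip}
Let $\gamma,\gamma'$ be geodesics of length at most $R$ starting at $p$. For all $s,t\in[\delta,1-\delta]$ and $r\le1$,
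\[
\sfd(\gamma_t,\gamma'_t)\le C\sfd(\gamma_s,\gamma'_s),\qquad\mm(B_r(\gamma_t))\le C\mm(B_r(\gamma_s)).
\]
Consequently $\gamma_s\mapsto\gamma_t$ is a well defined bi-Lipschitz map between compact sets, and it changes the measure of Borel sets by at most a factor $C$.
\end{corollary}

\begin{proof}
The second inequality is in Lemma \ref{lem:B}. For $t\ge s$ the first one is Theorem \ref{thm:curves}. Let $t<s$. It is enough to show that $\sfd(\gamma_s,\gamma'_s)<r\le1$ implies $\sfd(\gamma_t,\gamma'_t)\le Cr$.

Apply Lemma \ref{lem:Harnack} to the two functions $f_s+g_s$ associated with $\gamma$ and $\gamma'$. We find $z\in B_r(\gamma_s)$ at which both are at most $Cr^2$. Follow a geodesic from $p$ to $z$ during $[0,s]$, and continue along a geodesic to $\gamma_1$ or to $\gamma'_1$. This gives curves $\sigma,\sigma'$ with excess at most $Cr^2$ and $\sigma_t=\sigma'_t$. Theorem \ref{thm:curves}, applied to the time reversals of $\gamma,\sigma$ and of $\gamma',\sigma'$, shows that $\sigma_t$ is within $Cr$ of both $\gamma_t$ and $\gamma'_t$.

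For the last claim, cover a compact set by the $r$-balls centred at a maximal $r$-separated subset. Use the two inequalities and doubling, and let $r\downarrow0$.
\end{proof}

\section{Geodesic flows and Lipschitz charts}\label{S:flows}

The aim of this section is to prove that Cheeger's charts are bi-Lipschitz on large sets. For $p\in\mathcal P$ and an integer $j\ge2$, put $s=1-1/j$. Let $G=G(p,j)$ be the compact set of points $\gamma_s$, where $\gamma$ is a geodesic of length at most $j$ starting at $p$. For each $p$, these sets cover almost all of $X$ as $j$ varies. Define the \emph{flow}
\[
\Phi:G\times[0,1]\to G,\qquad\Phi_h(\gamma_s):=\gamma_{e^{-h}s}.
\]
By Corollary \ref{cor:bilip}, $\Phi$ is Lipschitz. The maps $\Phi_h$ are uniformly bi-Lipschitz and preserve null sets in both directions. Also $\Phi_{h+h'}=\Phi_h\circ\Phi_{h'}$ for $h+h'\le1$. By Lemma \ref{lem:first}, the initial velocity of $h\mapsto\Phi_h(y)$, read in a chart, is $-\sfd_p\nabla\sfd_p(y)\in T_y$ for a.e. $y\in G$.

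A \emph{composition} of $k$ flows is a map
\[
\Psi(x,h)=\Phi^k_{h_k}\circ\dots\circ\Phi^1_{h_1}(x)
\]
on its natural domain $\cD\subset X\times[0,1]^k$; for $k=0$ it is the identity. There are countably many compositions. Each is Lipschitz, and its slices $\Psi(\cdot,h)$ are uniformly bi-Lipschitz and pull back null sets to null sets. For a.e. $(x,h)\in\cD$, Rademacher's theorem in the chart containing $\Psi(x,h)$ defines a linear map $\partial_h\Psi(x,h):\R^k\to T_{\Psi(x,h)}$.

\begin{lemma}\label{lem:rank}
For a.e. $x$ there is a composition $\Psi$ such that $\partial_h\Psi(x,h)$ is onto for a set of $h$ of positive measure.
\end{lemma}

\begin{proof}
Fix a flow $\Phi$ and $h'\in[0,1]$. Cheeger's theorem, applied to the chart components of $\Phi_{h'}$, gives a differential $D\Phi_{h'}(y):T_y\to T_{\Phi_{h'}(y)}$ for a.e. $y\in G$. The same holds for $\Phi_{h'}^{-1}$. By uniqueness of differentials, $D\Phi_{h'}(y)$ is an isomorphism a.e. In particular $\dim T_{\Psi(x,h)}=\dim T_x$ a.e., for every composition.

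Let $\Psi'(x,h,h')=\Phi_{h'}(\Psi(x,h))$. The chain rule and the semigroup property give, almost everywhere,
\[
\partial_{(h,h')}\Psi'=D\Phi_{h'}(y)\circ\big(\partial_h\Psi,\ -\sfd_p\nabla\sfd_p(y)\big),\qquad y=\Psi(x,h).
\]
At a.e. $(x,h)$ where $\partial_h\Psi$ is not onto, Lemma \ref{lem:span} provides $p$ with $\nabla\sfd_p(y)$ outside its range, and $y\in G(p,j)$ for some $j$. Appending the corresponding flow raises the rank by one for a.e. $h'$. As there are countably many flows, for a.e. $x$ we reach rank $\dim T_x$ on a set of positive measure after finitely many steps.
\end{proof}

\begin{proposition}\label{prop:inj}
For every chart $(U,\phi)$ and a.e. $x_0\in U$,
\[
\liminf_{x\to x_0}\frac{|\phi(x)-\phi(x_0)|}{\sfd(x,x_0)}>0 .
\]
\end{proposition}

\begin{proof}
Fix a composition $\Psi$ and a second chart $(U',\phi')$. Consider the set of $(x,h)\in\cD$ such that $x\in U$, $\Psi(x,h)\in U'$ and $\partial_h\Psi$ is onto. On it we can write $d_x(\phi'\circ\Psi)=\partial_h(\phi'\circ\Psi)\,T$ for a measurable matrix $T=T(x,h)$. Let $\cD'$ be a Borel subset on which $T$ is bounded. By Lemma \ref{lem:rank} and Fubini's theorem, it suffices to prove the claim at $x_0$ for a.e. $(x_0,h_0)\in\cD'$.

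So we may assume that $(x_0,h_0)$ is a density point of $\cD'$ and a Lebesgue point of $T\mathbf 1_{\cD'}$. We may also assume that $x_0$ is a density point of the slice $\cD'_0=\{x:(x,h_0)\in\cD'\}$. Put $T_0=T(x_0,h_0)$. In this proof constants may depend on all these data, but not on $z,r,\varepsilon$ below.

For $z\in\mathcal P$, extend $\sfd_z\circ\Psi$ from $\cD'$ to a $C$-Lipschitz function $u_z$ on $X\times\R^k$. For a.e. $(x,h)\in\cD'$, the function $\sfd_z$ is differentiable at $\Psi(x,h)$, and $x$ and $h$ are density points of the respective slices of $\cD'$. The chain rule then gives
\begin{equation}\label{eq:T}
d_xu_z=\partial_hu_z\;T\,d\phi\qquad\text{a.e. on }\cD'.
\end{equation}
Fix $\varepsilon\in(0,1)$. Let $\varrho$ be a standard mollifier on $\R^k$ at scale $\varepsilon r$, and set
\[
h(x):=h_0-T_0\big(\phi(x)-\phi(x_0)\big),\qquad v_z(x):=\int u_z(x,h)\,\varrho(h-h(x))\,dh .
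\]
The functions $v_z$ are $C$-Lipschitz, and $|v_z(x)-u_z(x,h(x))|\le C\varepsilon r$. Differentiating, and integrating by parts in $h$, we find for a.e. $x$
\[
dv_z(x)=\int\big(d_xu_z-\partial_hu_z\,T_0\,d\phi\big)\,\varrho(h-h(x))\,dh .
\]
By \eqref{eq:T}, the term in parentheses has norm at most $C|T-T_0|$ on $\cD'$, and at most $C$ elsewhere. Hence $\fint_{B_{4r}(x_0)}|dv_z|\to0$ as $r\downarrow0$, \emph{uniformly in $z$}. By the Poincar\'e inequality, the Lipschitz bound and doubling, the oscillation of $v_z$ on $B_{2r}(x_0)$ is $o(r)$, uniformly in $z$.

For $x\in\cD'_0$ and $r=\sfd(x,x_0)$ we conclude that
\begin{align*}
cr\le\sfd\big(\Psi(x,h_0),\Psi(x_0,h_0)\big)&=\sup_z|u_z(x,h_0)-u_z(x_0,h_0)|\\
&\le C|\phi(x)-\phi(x_0)|+C\varepsilon r+o(r).
\end{align*}
Choosing $\varepsilon$ small proves the claim along $\cD'_0$. This suffices, since $x_0$ is a density point of $\cD'_0$.
\end{proof}

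\section{Proof of Theorem \ref{thm:main}}\label{S:main}

\subsection{Rectifiability and constancy of the dimension}
Let $(U,\phi)$ be a chart of dimension $n$. By Proposition \ref{prop:inj}, almost all of $U$ is covered by the sets
\[
\{x\in U:\ |\phi(y)-\phi(x)|\ge\sfd(x,y)/j\ \text{ for all }y\in B_{1/j}(x)\},\qquad j\geq1.
\]
Cutting them into pieces of diameter less than $1/j$, we obtain sets on which $\phi$ is bi-Lipschitz. As $\phi_\sharp(\mm\llcorner U)$ is absolutely continuous, on each piece $\mm=\theta\cH^n$ for some $\theta$. We discard the set where $\theta=0$.

By Kirchheim's theorem \cite{Ki}, each piece has $\cH^n$-density one at almost all of its points. It is also covered, up to a null set, by countably many sets that are $2$-bi-Lipschitz to subsets of $n$-dimensional normed spaces. With the Lebesgue differentiation theorem for $\mm$, the first fact gives
\begin{equation}\label{eq:density}
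\lim_{r\downarrow0}\frac{\mm(B_r(x))}{\omega_nr^n}=\theta(x)\in(0,\infty)\qquad\text{for a.e. }x\in U.
\end{equation}

For $\mm\otimes\mm$-a.e. $(x,y)$, a geodesic $\gamma$ from $x$ to $y$ can be prolonged beyond $y$, and its reversal can be prolonged beyond $x$. By Corollary \ref{cor:bilip}, both $\mm(B_r(x))$ and $\mm(B_r(y))$ are then comparable to $\mm(B_r(\gamma_{1/2}))$ as $r\downarrow0$. So \eqref{eq:density} forces all charts of positive measure to have the same dimension $n$. Since \eqref{eq:contr} gives $\mm(B_r(x))\ge c(x)r^N$ for $r\le1$, we have $n\le N$. This proves (i).

\subsection{A Wronskian inequality}
Fix $R>0$, $\delta\in(0,1/8)$ and $\beta\in(0,1/2)$. Constants may depend on $K,N,\Lambda,R,\delta$, but \emph{not on $\beta$}. Consider geodesics $\gamma:[-\beta,1]\to X$ with $\sfd(\gamma_0,\gamma_1)\le2R$, and the \emph{quadruples} of points $z_i=\gamma_{t_i}$, where
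\[
t_0=0,\qquad t_1=\beta,\qquad t_2=1-2\delta,\qquad t_3=1-\delta .
\]
Suppose that $z_i$ is fixed and that $j,k$ lie on the same side of $i$. By Corollary \ref{cor:bilip}, the map $z_j\mapsto z_k$ is bi-Lipschitz and preserves null sets in both directions. (Its constants depend on $\beta$, and we use them only qualitatively.) Thus any two points of a quadruple determine the others. By Fubini's theorem, the notion of ``almost every quadruple'' defined by $\mm\otimes\mm$ is the same for all pairs $(z_i,z_j)$.

By Kirchheim's and John's theorems and \eqref{eq:density}, almost all of $X$ is covered by countably many compact \emph{pieces} with the following properties:
\begin{itemize}
\item each piece is $C(n)$-bi-Lipschitz to a subset of $\R^n$, with which we identify it;
\item on each piece $\theta$ varies by at most a factor $2$;
\item $\mm(B_r(z))\le C(n)\theta(z)r^n$ for $z$ in the piece and $r$ below a threshold depending on the piece.
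\end{itemize}
Restrict to quadruples lying in four given pieces. Then $z_1$ and $z_2$ are functions of $w=(z_0,z_3)\in\R^{2n}$, Lipschitz in $z_0$ and in $z_3$ separately. A measurable map with approximate partial derivatives a.e. agrees with $C^1$ maps outside sets of arbitrarily small measure \cite[3.1.4, 3.1.16]{Fe}. So almost all of their domain is covered by countably many compact sets $W$ on which $z_i=Z_i(w)$, with $Z_i\in C^1(\R^{2n},\R^n)$.

Each pair $(Z_i,Z_j)$, $i\neq j$, maps subsets of $W$ of positive measure to sets of positive measure. Hence its differential is invertible a.e. on $W$. Subdividing further, we assume that each pair is a diffeomorphism near $W$. In particular the matrices
\[
\sA(w):=\frac{\partial z_1}{\partial z_2}\ \text{ at fixed }z_0,\qquad\sB(w):=\frac{\partial z_2}{\partial z_1}\ \text{ at fixed }z_3
\]
are well defined, continuous and invertible.

\begin{lemma}\label{lem:W}
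$|\det\sA|\ge c\beta^n|\det\sB|$ a.e. on $W$.
\end{lemma}

\begin{proof}
For $i<j<k$ put
\[
E_{ijk}(x,y,z):=c_{t_j-t_i}(x,y)+c_{t_k-t_j}(y,z)-c_{t_k-t_i}(x,z)\ge0 .
\]
For any four points, with the obvious arguments,
\begin{equation}\label{eq:cocycle}
E_{012}+E_{023}=E_{123}+E_{013}.
\end{equation}
If $w\in W$ and $Z_j(w)+ra$ belongs to the $j$-th piece, define
\[
Q^r_{ijk}(w,a):=r^{-2}E_{ijk}\big(Z_i(w),\,Z_j(w)+ra,\,Z_k(w)\big).
\]
Otherwise set $Q^r_{ijk}(w,a)=0$. For a.e. $w\in W$ the point $Z_j(w)$ is a density point of its piece. So the second case occurs on a subset of $W\times\R^n$ whose measure tends to $0$ locally as $r\downarrow0$.

\emph{Step 1: blow-up.}
The function $E_{ijk}(z_i,\cdot,z_k)$ is a nonnegative sum of two potentials and vanishes at $z_j$. By \eqref{eq:Lap}, \eqref{eq:Harnack} and the properties of the pieces, for each $\ell>0$ and all small $r$,
\[
\Big(\fint_{|a|<\ell}Q^r_{ijk}(w,a)^\varkappa\,da\Big)^{1/\varkappa}\le\frac{C\ell^2}\beta\qquad\forall w\in W.
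\]
So along a sequence $r\downarrow0$ the functions $Q^r_{ijk}$ converge weakly in $L^\varkappa_{\rm loc}(\R^{2n}\times\R^n)$ to limits $Q_{ijk}\ge0$.

Next, replace $\gamma|_{[t_1,t_3]}$ by a broken geodesic passing through a point $z\in B_1(z_2)$ at time $t_2$. The resulting curve on $[0,1]$ has excess $E_{123}(z_1,z,z_3)$ and agrees with $\gamma$ on $[1-\delta,1]$. Theorem \ref{thm:curves} for the reversed curves gives $E_{123}(z_1,z,z_3)\ge c\,\sfd^2(z,z_2)$. Hence, for a.e. $w\in W$,
\begin{equation}\label{eq:growth}
\fint_{|a|<\ell}Q_{012}(w,a)\,da\le\frac{C\ell^2}\beta\quad\forall\ell>0,\qquad Q_{123}(w,a)\ge c|a|^2\quad\text{for a.e. }a.
\end{equation}

\emph{Step 2: a functional equation.}
Evaluate \eqref{eq:cocycle} at the four points $Z_0(w)$, $Z_1(w)+ra$, $Z_2(w)+rb$, $Z_3(w)$. Define $(w',a')$ by
\[
Z_0(w')=Z_0(w),\qquad Z_2(w')=Z_2(w)+rb,\qquad Z_1(w')+ra'=Z_1(w)+ra .
\]
Define $(w'',b')$ symmetrically, keeping $Z_3$ fixed. Whenever $w,w',w''\in W$ and the four points lie in their pieces,
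\[
Q^r_{012}(w',a')+Q^r_{023}(w,b)=Q^r_{123}(w'',b')+Q^r_{013}(w,a).
\]
By the density property above and the continuity of translations in $L^1$, these conditions fail on a subset of $W\times\R^{2n}$ whose measure tends to $0$ locally.

As $r\downarrow0$, the change of variables $(w,a,b)\mapsto(w',a',b)$ converges locally uniformly to $(w,a-\sA(w)b,b)$, and its Jacobian tends to $1$. Likewise $(w'',b')\to(w,b-\sB(w)a)$. All four terms are locally equi-integrable, so we may pass to the weak limit. For a.e. $w\in W$, omitting $w$ from the notation, we get
\[
Q_{012}(a-\sA b)+Q_{023}(b)=Q_{123}(b-\sB a)+Q_{013}(a)\qquad\text{for a.e. }(a,b).
\]

\emph{Step 3: solution of the equation.}
We argue as in the classical Darmois--Skitovich theorem. Applying $\partial_a\partial_b$ in the sense of distributions gives
\begin{equation}\label{eq:mixed}
D^2Q_{012}(a-\sA b)\,\sA=\sB^{T}D^2Q_{123}(b-\sB a).
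\end{equation}
The linear map $(a,b)\mapsto(a-\sA b,\,b-\sB a)$ is invertible. Indeed, let $\xi\in\R^{2n}$ be the vector with $DZ_1\xi=a$ and $DZ_2\xi=b$. If $a=\sA b$ and $b=\sB a$, then $DZ_0\xi=DZ_3\xi=0$, so $\xi=0$.

The two sides of \eqref{eq:mixed} thus depend on independent variables, and are constant. So $Q_{012}$ and $Q_{123}$ are quadratic polynomials, whose Hessians $\mathsf H,\mathsf H'$ satisfy $\mathsf H\sA=\sB^T\mathsf H'$. By \eqref{eq:growth}, $0\le\mathsf H\le(C/\beta)\,{\rm Id}$ and $\mathsf H'\ge c\,{\rm Id}$. Taking determinants concludes the proof.
\end{proof}

At fixed $z_3$, the map $z_1\mapsto z_2$ is the contraction towards $z_3$ by a factor at least $\delta$; recall that the geodesic from $z_3$ to $z_1$ is unique. So \eqref{eq:contr} and the area formula give
\[
\theta(z_2)\,|\det\sB|\ge c\,\theta(z_1)\qquad\text{a.e.}
\]
At fixed $z_0$, the Jacobian of $z_2\mapsto z_1$ with respect to $\mm$ is comparable to $\theta(z_1)|\det\sA|/\theta(z_2)$. By Lemma \ref{lem:W} it is at least $c\beta^n\theta(z_1)^2/\theta(z_2)^2$.

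Consequently the following holds for a.e. $p$. If $Y$ is a Borel set of points $z_2$ of quadruples with $z_0=p$, and $Y'$ is the set of the corresponding points $z_1$, then
\begin{equation}\label{eq:jac}
\mm(Y')\ge c\beta^n\int_Y\frac{\theta(z_1)^2}{\theta(z_2)^2}\,d\mm(z_2).
\end{equation}

\subsection{Boundedness of the density}
Let $B=B_r(x)$ with $r\le R$, and let $\Theta$ be as in (ii). For a.e. $(p,z)\in B\times B$, the geodesic $\gamma$ from $p$ to $z$ can be prolonged backwards. It is therefore unique, and it defines a quadruple for all small $\beta$.

For fixed $z$ and $\beta\le1/2$, the map $p\mapsto\gamma_\beta$ pushes $\mm\llcorner B$ to a measure bounded by $C\mm$, by \eqref{eq:contr}. It converges uniformly to the identity as $\beta\downarrow0$. By Lusin's theorem, $\theta(\gamma_\beta)\to\theta(p)$ in measure on $B\times B$. We pass to a sequence $\beta\downarrow0$ along which the convergence holds a.e.

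Fix a typical $p\in B$ and a small $\beta$ in this sequence. There is a compact $Z\subset B$ with $\mm(Z)\ge(1-\delta)\mm(B)$ such that, for $z\in Z$, the geodesic $\gamma$ extends to $[-\beta,1]$ and $\theta(\gamma_\beta)\ge\theta(p)/2$. Let $Y$ be the set of the corresponding points $\gamma_{1-2\delta}$. Then $Y\subset B_{(1+4\delta)r}(x)$, and \eqref{eq:contr} gives
\[
\mm(Y)\ge(1-C_0\delta)\,\mm(B),\qquad\mm\big(B_{(1+4\delta)r}(x)\big)\le(1+C_0\delta)\,\mm(B),
\]
with $C_0=C_0(K,N,R)$. We now fix $\delta=\delta(K,N,R)$ so small that these bounds imply $\mm(B\setminus Y)\le\mm(B)/4$. Then $\theta\le\Theta$ on a subset of $Y$ of measure at least $\mm(B)/4$.

Since $Y'\subset B_{2\beta r}(p)$, estimates \eqref{eq:jac} and \eqref{eq:density} give, for $\beta$ small,
\[
c\beta^n\,\frac{\theta(p)^2}{\Theta^2}\,\mm(B)\le\mm(Y')\le C\,\theta(p)\,(\beta r)^n .
\]
Hence $\theta(p)\le C\Theta^2r^n/\mm(B)$ for a.e. $p\in B$. As $\theta$ is finite a.e., every ball admits a finite $\Theta$. This proves (ii). Taking $\Theta=\|\theta\|_{L^\infty(B,\mm)}$ in (ii) gives (iii). \qed

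\begin{proof}[Proof of Corollary \ref{cor:Finsler}]
The manifolds satisfy $\CD(K,N)$ by Ohta's theorem \cite{Oh}, and so does the limit; in particular it is $\CD^*(K,N)$. The Hessians of their dual energies are the inverses of the tensors $g_v$, so the manifolds satisfy \eqref{eq:Lambda}.

Along a convergent sequence of $\CD(K,\infty)$-spaces the Cheeger energies converge in the sense of Mosco \cite{GMS}. That is, they are lower semicontinuous under weak $L^2$-convergence, and every limit function has a strongly convergent recovery sequence. The upper bound in \eqref{eq:Lambda} passes to the limit by using recovery sequences for $f$ and $g$. The lower bound passes to the limit by using recovery sequences for $f+g$ and $f-g$. Thus Theorems \ref{thm:main} and \ref{thm:curves} apply.
\end{proof}

\end{document}
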